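\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{coro}[lem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\X}{\mathcal X}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\begin{document}
\sloppy
\title{On $q$-deformed stochastic quantization and the planar limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study the $\Phi^4$ equation in two space dimensions driven by
$q$-Gaussian white noise, $-1<q<1$. For every coupling constant, and on the
whole plane, the renormalized equation has a unique solution for all times.
It differs from the free field by a function whose operator norm is bounded
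independently of the initial condition. At weak coupling there is exactly
one stationary solution, and it is not $q$-Gaussian.

The estimates also hold for $N\times N$ random matrices, uniformly in $N$
and in the lattice spacing. We deduce that at weak coupling the Hermitian
matrix $\Phi^4_2$ measures on the torus have a joint continuum and large $N$
limit, both for traces and for operator norms. The limit is the stationary
solution with $q=0$. The dynamics converge at every coupling.
\end{abstract}
\maketitle

\section{Introduction}
This paper has two purposes. One is to construct, by $q$-deformed stochastic
calculus, an interacting Euclidean field made of bounded operators. The other
is to show that for $q=0$ this field is the large $N$ limit of a matrix field
theory.

\subsection{Three examples of stochastic quantization}
The first example is commutative. The Euclidean $\Phi^4_2$ measure is the
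equilibrium of
$$\partial_t\phi=(\Delta-1)\phi-\lambda(\phi^3-3c\phi)+\xi ,$$
where $\xi$ is white noise in time and two space variables and $c$ is a
logarithmically divergent constant. Da Prato and Debussche \cite{DaD} solved
this equation on the torus by writing $\phi=X+v$, with $X$ the solution for
$\lambda=0$. Mourrat and Weber \cite{MuW} solved it on the plane, where the
unboundedness of the noise forces the use of weighted spaces.

In the second example $\phi$ is a Hermitian $N\times N$ matrix. As
't~Hooft observed \cite{Ho1}, only planar Feynman diagrams survive when
$N\to\infty$, and planar expansions can converge \cite{Ho2}. The problem is
to show that the measures themselves have a limit, the so-called master
field. For finitely many matrices with a convex interaction this can be done
by free stochastic calculus \cite{GuS}. In field theory the number of
matrices is infinite and renormalization destroys convexity. The limit of
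the $O(N)$ vector model, which is Gaussian, was obtained by stochastic
quantization in \cite{SSZZ}. We know of no earlier proof for the matrix
$\Phi^4_2$ model.

The third example is noncommutative from the start. \'Sniady \cite{Sni}
built a stochastic calculus on the $q$-Fock space of Bo\.zejko and Speicher
\cite{BoS}, with all integrals estimated in the operator norm. Its It\^o
formula contains a map, denoted there by $P_0$ and here by $\Gamma$, which
multiplies a Wick product of length $j$ by $q^j$. Integration against
$q$-Brownian motion was developed further in \cite{Don,DeS}, following the
free case \cite{BiS}, and stochastic differential equations in $L^p$ are
solved in \cite{JKN}. The deformed quantization equation is
\begin{equation}\label{eq:formal}
\partial_t\phi=(\Delta-1)\phi
-\lambda\bigl(\phi^3-c(2+\Gamma)\phi-\mu\phi\bigr)+\xi ,
\end{equation}
where $\xi$ is $q$-Gaussian white noise, $\lambda>0$ and $\mu\in\R$.

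The closest earlier work is that of Chandra, Hairer and Peev \cite{CHP}, who
developed a local solution theory for such equations, also in three space
dimensions. A difficulty identified there is the product $XvX-c\Gamma v$,
in which the unknown stands between two singular factors. They control it
by a Banach algebra norm stronger than the operator norm. To our knowledge,
no operator norm bound for large times was known.

\subsection{Overview of this paper}
We stay in the operator norm and use the fact that $v$ is adapted. The
maximum principle then becomes available.

In Section \ref{sec:gauss} we prove a Khintchine inequality with
coefficients from the past, for $q$-Gaussian operators and for random
matrices. In Section \ref{sec:int} we use it to bound the time integral of
the renormalized nonlinearity along an adapted process. The coefficients
are frozen on dyadic intervals, as in the sewing lemmas of \cite{Gub,Le}.

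Section \ref{sec:apriori} is deterministic. It shows that a solution started
at time $t_0$ satisfies
$$\sup_x\|\phi_t(x)-X_t(x)\|\le
C\Bigl(1+\sqrt\lambda+\frac1{\sqrt{\lambda(t-t_0)}}\Bigr),$$
whatever its initial condition. The use of the maximum principle on a time
scale determined by the size of the solution comes from the commutative work
of Moinat and Weber \cite{MoW}.

The two main results follow. Theorem \ref{th:field} in Section
\ref{sec:field} gives the global solution of \eqref{eq:formal} on the plane
for all $q\in(-1,1)$ and $\lambda>0$, and the stationary field for small
$\lambda$. Theorem \ref{th:planar} in Section \ref{sec:planar} identifies the
case $q=0$ with the continuum and large $N$ limit of the matrix model.

\section{Deformed Gaussian operators and random matrices}\label{sec:gauss}
We treat two models in parallel. In both, $H$ is a real Hilbert space and
$\|b\|$ is the operator norm of $b$. The letter $C$ stands for constants
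depending at most on $q$ and $\mu$.

\subsection{The Fock model}
Fix $q\in(-1,1)$. The following facts can be found in \cite{BoS,BKS}. The
operators $B(f)=a(f)+a^*(f)$, $f\in H$, on the $q$-Fock space satisfy
$\|B(f)\|\le2\|f\|/\sqrt{1-|q|}$. They generate a unital $C^*$-algebra
$\A(H)$ on which the vacuum state $\tau$ is a faithful trace. Odd moments
vanish, and
\begin{equation}\label{eq:wick}
\tau\bigl(B(f_1)\cdots B(f_{2m})\bigr)=
\sum_\pi q^{{\rm cr}(\pi)}\prod_{\{i,j\}\in\pi}\langle f_i,f_j\rangle ,
\end{equation}
where $\pi$ runs over pair partitions and ${\rm cr}$ counts crossings.

For $k$ in the algebraic tensor power $H^{\otimes j}$, the Wick product
$W(k)\in\A(H)$ is determined by $W(k)\Omega=k$. A contraction $U$ of $H$
induces a unital, completely positive, trace preserving map
$W(k)\mapsto W(U^{\otimes j}k)$. The projection onto a subspace $K$ induces
the conditional expectation $E_K$ onto $\A(K)$. The map induced by
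$q\cdot{\rm Id}$ is $\Gamma$. We have
\begin{gather}
E_K\bigl[B(f)\,b\,B(g)\bigr]=\langle f,g\rangle\,\Gamma b
\qquad(b\in\A(K),\ f,g\perp K),\label{eq:ito}\\
W(f^{\otimes2})=B(f)^2-\|f\|^2,\qquad
W(f^{\otimes3})=B(f)^3-\|f\|^2(2+\Gamma)B(f).\label{eq:herm}
\end{gather}
In this model we put $\nn b=\|b\|$.

\subsection{The matrix model}
Let $N\ge32$. Now $B(f)$, $f\in H$, is a centered Gaussian family of
Hermitian $N\times N$ matrices with
$$\E\,B(f)_{ij}B(g)_{kl}=N^{-1}\langle f,g\rangle\delta_{il}\delta_{jk}.$$
We put $\Gamma b=\tr(b)1$, where $\tr$ is the normalized trace. The matrix
$W(f_1\otimes\dots\otimes f_j)$ is the product $B(f_1)\cdots B(f_j)$ in which
every product of entries is replaced by its classical Wick product.

Fix a $\sigma$-field independent of all $B(f)$; it will carry the initial
condition. By $\A(K)$ we mean the random matrices measurable with respect to
this $\sigma$-field and the $B(f)$, $f\in K$, and by $E_K$ the corresponding
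conditional expectation. Then \eqref{eq:ito} and \eqref{eq:herm} remain
true. In this model we put $\nn b=(\E\|b\|^N)^{1/N}$.

\subsection{A Khintchine inequality}
\begin{theo}\label{th:khin}
Let $e_1,\dots,e_d$ be orthonormal vectors orthogonal to $K$, and let
$b_1,\dots,b_d\in\A(K)$. In both models
$$\nn{\textstyle\sum_iB(e_i)b_i}\le C\Bigl(\sum_i\nn{b_i}^2\Bigr)^{1/2}.$$
\end{theo}
\begin{proof}
Let $y=\sum B(e_i)b_i$. In the Fock model we may assume that the $b_i$ are
polynomials in $B(f_1),\dots,B(f_l)$, with $f_\alpha\in K$ orthonormal. By
\eqref{eq:wick}, $\tau((y^*y)^m)$ is a sum of terms $\tau_\pi$, indexed by a
pair partition $\pi$ of the $2m$ factors $B(e_i)$ and a choice of indices
$i_1,\dots,i_m$, one for each pair. The number $\tau_\pi$ is the trace of the
corresponding word after both factors of the $j$-th pair have been replaced
by $B(g_j)$, where $g_1,\dots,g_m$ are new orthonormal vectors orthogonal to
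$K$. We claim that
\begin{equation}\label{eq:pair}
|\tau_\pi|\le|q|^{{\rm cr}(\pi)}\prod_{j=1}^m\|b_{i_j}\|^2 .
\end{equation}

We use Speicher's model with random signs \cite{Spe}, in the manner of
\cite{Bia}. Take selfadjoint unitaries $\gamma_{\alpha,r}$ ($\alpha\le l$,
$r\le M$) and $\gamma_j$ ($j\le m$), any two of which commute or anticommute
according to independent signs of mean $q$. Equip their algebra with the
trace vanishing on nontrivial reduced words. Replace $B(f_\alpha)$ by
$M^{-1/2}\sum_r\gamma_{\alpha,r}$ and $B(g_j)$ by $\gamma_j$. Each $\gamma_j$
occurs exactly twice, so counting pairings shows that the expected trace of
the word tends to $\tau_\pi$ as $M\to\infty$.

Move all the $\gamma_j$ to the right and cancel them. Each crossing of $\pi$
produces the sign between the two $\gamma_j$'s involved. What remains is the
product of the $2m$ coefficients, each transformed by a trace preserving
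automorphism which changes the signs of some $\gamma_{\alpha,r}$. This
product is independent of the signs between the $\gamma_j$'s. By H\"older's
inequality the expected trace is bounded by $|q|^{{\rm cr}(\pi)}$ times the
product of the $L^{2m}$ norms of the coefficients. These norms converge to
the $L^{2m}(\tau)$ norms of the $b_{i_j}$, which proves \eqref{eq:pair}.

The sum $\sum_\pi|q|^{{\rm cr}(\pi)}$ is a moment of a $|q|$-Gaussian
operator. Therefore
$$\tau((y^*y)^m)\le\Bigl(\frac4{1-|q|}\sum_i\|b_i\|^2\Bigr)^m ,$$
and it remains to let $m\to\infty$.

In the matrix model, condition on the $b_i$ and put
$\sigma^2=\sum\|b_i\|^2$. For unit vectors $x,x'$ the number
$\langle x,yx'\rangle$ is a centered complex Gaussian variable of variance at
most $\sigma^2/N$. A $\frac14$-net of the unit sphere with $9^{2N}$ points
gives
$$\mathbb P(\|y\|>2t\sigma)\le4\cdot9^{4N}e^{-Nt^2/4}.$$
So the conditional $L^{2N}$ norm of $\|y\|$ is at most $C\sigma$. Minkowski's
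inequality finishes the proof.
\end{proof}

\subsection{Wick products with an insertion}
Let $\|k\|_2$ be the undeformed Hilbert norm of a tensor, and $\|k\|_1$ the
trace norm of $k\in H\otimes H$. We define, linearly in the first argument,
$$S(f\otimes g,b)=B(f)\,b\,B(g)-\langle f,g\rangle\Gamma b .$$
If $\|b\|\le1$ then $\nn{S(k,b)}\le C\|k\|_1$. In the matrix model this uses
the $L^{2N}$ bound from the last proof. Thus $S(k,b)$ is defined for all $k$
of trace class.

\begin{coro}\label{co:wick}
For $j\le3$ and $k\in H^{\otimes j}$ we have $\nn{W(k)}\le C\|k\|_2$. If
$\Pi$ is the projection onto $K$, $b\in\A(K)$ and $\|b\|\le1$, then
$$\nn{S(k,b)}\le C\bigl(\|k\|_2+\|(\Pi\otimes\Pi)k\|_1\bigr).$$
\end{coro}
\begin{proof}
Both parts follow by decoupling. Write $B=j^{-1/2}(B^1+\dots+B^j)$, where the
$B^i$ belong to orthogonal copies of $H$. Then
$$W(f_1\otimes\dots\otimes f_j)=j^{j/2}E_H[B^1(f_1)\cdots B^j(f_j)] .$$
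The map $E_H$ is contractive, so $j$ applications of Theorem \ref{th:khin}
give the first part.

For the second, split $k$ into four blocks according to
$H=K\oplus K^\perp$. The block in $K\otimes K$ is estimated by its trace
norm. The block in $K^\perp\otimes K$ has a Schmidt decomposition
$\sum\sigma_ie_i\otimes f_i$ and contributes
$\sum B(e_i)\,[\sigma_ibB(f_i)]$, to which Theorem \ref{th:khin} applies.
The block in $K\otimes K^\perp$ is handled by taking adjoints.

For the last block, let $B'$ belong to a new copy of $K^\perp$ and put
$B^\pm=(B\pm B')/\sqrt2$. By \eqref{eq:ito}, for $e,f\in K^\perp$,
$$S(e\otimes f,b)=2E_H\bigl[B^+(e)\,b\,B^-(f)\bigr].$$
Use the Schmidt decomposition again, and Theorem \ref{th:khin} with $K$
enlarged by the space of $B^-$.
\end{proof}

\section{Renormalized integrals}\label{sec:int}
\subsection{The heat semigroup}
In the Fock model the space $\D$ is either $\R^2$ or $\T^2=\R^2/\mathbb Z^2$.
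In the matrix model it is the discrete torus
$\T^2_n=(n^{-1}\mathbb Z/\mathbb Z)^2$, with the uniform probability measure
and the Laplacian $\Delta f(x)=n^2\sum_{y\sim x}(f(y)-f(x))$.

Let $\X$ be the $C^*$-algebra of bounded uniformly continuous functions on
$\D$ with values in $\A(H)$, respectively in $M_N(\mathbb C)$. Its norm is
$\|b\|=\sup_x\|b(x)\|$. We also use the weaker norm $\|b\|_*$, the supremum
over unit squares of the $L^8$ norm of $x\mapsto\|b(x)\|$. On a torus there
is just one unit square.

The semigroup $P_r=e^{r(\Delta-1)}$ is strongly continuous on $\X$. Its
kernel has mass $e^{-r}$ and satisfies $0\le p_r(x,y)\le C(1+r^{-1})e^{-r}$.
The standard heat kernel estimates, which are uniform in $n$, give
\begin{equation}\label{eq:heat}
\|\partial_r^jP_rb\|\le Cr^{-j}\|b\|,\qquad
\|\partial_r^jP_rb\|\le Cr^{-j-1/8}\|b\|_*
\end{equation}
for $j=0,1,2$ and $0<r\le2$.

\subsection{The regularized equation}
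From now on $H=L^2(\R\times\D)$ and $H_t=L^2((-\infty,t]\times\D)$. A
\emph{process} is a continuous function $v$ from a time interval to $\X$. In
the matrix model it is random, and statements about it are understood
pathwise. It is \emph{adapted} if $v_t(x)\in\A(H_t)$ for all $t$ and $x$.

The cutoff $\e$ belongs to $(0,1]$; on the discrete torus we also allow
$\e=0$. Put
$$\psi^\e_{t,x}(u,y)=1_{u\le t-\e}\,p_{t-u}(x,y),\qquad
X^\e_t(x)=B(\psi^\e_{t,x}),\qquad c_\e=\|\psi^\e_{t,x}\|^2 .$$
The process $X^\e$ is the stationary solution of the linear equation with
noise $P_\e\xi(t-\e)$. In the continuum
$c_\e\sim\frac1{8\pi}\log\frac1\e$. Put further
$$Z^\e_{j,t}(x)=W\bigl((\psi^\e_{t,x})^{\otimes j}\bigr),\qquad
S^\e_t(b)=X^\e_t\,b\,X^\e_t-c_\e\Gamma b .$$
By \eqref{eq:herm}, equation \eqref{eq:formal} with this noise and $c=c_\e$
becomes, for $\phi=X^\e+v$,
\begin{equation}\label{eq:mild}
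v_t=P_{t-t_0}v_{t_0}-\lambda\int_{t_0}^tP_{t-u}
\bigl(v_u^3+G^\e_u(v_u)\bigr)\,du ,
\end{equation}
where, omitting $\e$ and the time,
$$G(v)=v^2Z_1+vZ_1v+Z_1v^2+vZ_2+Z_2v+S(v)+Z_3-\mu(Z_1+v).$$
The initial condition $v_{t_0}\in\X$ is always selfadjoint, with values in
$\A(H_{t_0})$. Picard iteration gives a unique local solution, and it is
selfadjoint and adapted.

When two cutoffs are compared we write $\eta=\max(\e,\e')^{1/32}$ if
$\e\ne\e'$, and $\eta=0$ if $\e=\e'$.

\subsection{Integrals with a constant coefficient}
\begin{lem}\label{lem:const}
Let $J=[s,t]$ have length $|J|\le1$, let $x\in\D$, and let $b\in\X$ have
values in $\A(H_s)$, with $\|b\|\le1$. Then, for $j\le3$,
$$\nn{\textstyle\int_JZ^\e_{j,u}(x)\,du}
+\nn{\textstyle\int_JS^\e_u(b)(x)\,du}\le C|J|^{15/16}.$$
For $Z_j^\e-Z_j^{\e'}$ and $S^\e-S^{\e'}$ the same bound holds with an
additional factor $\eta$.
\end{lem}
\begin{proof}
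Write $\psi^\e_u=\psi^\e_{u,x}$ and
$k^\e_j=\int_J(\psi^\e_u)^{\otimes j}du$. The two integrals are $W(k^\e_j)$
and $S(k^\e_2,b(x))$, so we can use Corollary \ref{co:wick} with $K=H_s$.
Put $\ell(r)=1+\log_+(1/r)$. The bound on $p_r$ gives
$$0\le\langle\psi^\e_u,\psi^{\e'}_{u'}\rangle\le C\ell(|u-u'|),\qquad
\|\Pi\psi^\e_u\|^2\le C\ell(u-s).$$
Hence $\|k^\e_j\|_2\le C|J|\,\ell(|J|)^{3/2}$ and
$\|(\Pi\otimes\Pi)k^\e_2\|_1\le C|J|\,\ell(|J|)$. This proves the first
claim.

Let $\e'<\e$ and $\delta=\min(\e,|J|)$. The functions $\psi^\e_u$ and
$\psi^{\e'}_u$ agree at times before $u-\e$. Consequently the tensors
$(\psi^\e_u)^{\otimes j}-(\psi^{\e'}_u)^{\otimes j}$ belonging to times $u$
more than $\e$ apart are orthogonal. Moreover
$\Pi\psi^\e_u=\Pi\psi^{\e'}_u$ for $u\ge s+\e$. Thus
$$\|k^\e_j-k^{\e'}_j\|_2^2\le C|J|\,\delta\,\ell(\delta)^3,\qquad
\|(\Pi\otimes\Pi)(k^\e_2-k^{\e'}_2)\|_1\le C\delta\,\ell(\delta).$$
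Both norms are therefore at most $C|J|^{15/16}\e^{1/32}$.
\end{proof}

\subsection{Integrals along an adapted process}
For a process $v$ on $[a,a+h]$, $h\le1$, we put
$$\|v\|_{a,h}=\sup_{a\le t\le a+h}\|v_t\|+
\sup_{a<s<t\le a+h}\Bigl(\frac{s-a}{t-s}\Bigr)^{1/2}\|v_t-v_s\| .$$
Below, $\sup\|v\|$ is taken over the same interval.

\begin{theo}\label{th:int}
Let $v,v'$ be adapted processes on $[t_0,t_0+T]$ and let $\e,\e'$ be two
cutoffs. There is $\Lambda\ge1$ such that, for all intervals
$J\subset[a,a+h]\subset[t_0,t_0+T]$ with $h\le1$,
\begin{align}
\Bigl\|\int_JG^\e_u(v_u)\,du\Bigr\|_*&\le
\Lambda|J|^{7/8}\,(1+\sup\|v\|)(1+\|v\|_{a,h}),\label{eq:A}\\
\Bigl\|\int_J\bigl(G^\e_u(v_u)-G^{\e'}_u(v'_u)\bigr)du\Bigr\|_*&\le
\Lambda|J|^{7/8}\,\Theta\,(\|v-v'\|_{a,h}+\eta\Theta),\label{eq:B}
\end{align}
where $\Theta=1+\|v\|_{a,h}+\|v'\|_{a,h}$, and such that \eqref{eq:A} also
holds for $v'$ and $\e'$.

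There is a constant $\Lambda_0$, depending only on $q$ and $\mu$, with the
following property. In the Fock model one can take $\Lambda=\Lambda_0$. In
the matrix model $\Lambda$ is random and
$\mathbb P(\Lambda>\Lambda_0)\le(T+1)e^{-N}$.
\end{theo}
\begin{proof}
For a dyadic interval $I=[i2^{-m},(i+1)2^{-m}]$, $m\ge0$, let $I_-$ be its
left end and $\hat I$ its parent. Let $\Lambda_1$ be the supremum of the
numbers
$$|I|^{-7/8}\Bigl\|\int_IZ_{j,u}\,du\Bigr\|_*,\qquad
|I|^{-7/8}\|b\|^{-1}\Bigl\|\int_IS_u(b)\,du\Bigr\|_*$$
(with $0/0=0$) over the following choices:
\begin{itemize}
\item $I\subset[t_0,t_0+T]$ is dyadic and $j\le3$;
\item $(Z_j,S)$ is $(Z^\e_j,S^\e)$, or $(Z^{\e'}_j,S^{\e'})$, or, if
$\eta\ne0$, their difference divided by $\eta$;
\item $b$ is $w_{I_-}$ or, when defined, $w_{I_-}-w_{\hat I_-}$, where
$w\in\{v,v',v-v'\}$.
\end{itemize}
Each $b$ has values in $\A(H_{I_-})$, so Lemma \ref{lem:const} applies to
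$b/\|b\|$. In the Fock model it gives $\Lambda_1\le C$. In the matrix model
it shows, together with Minkowski's inequality, that each of our numbers has
$L^N$ norm at most $C|I|^{1/16}$. Since $N\ge32$,
$$\E\Lambda_1^N\le C^N(T+1)\sum_{m\ge0}2^m2^{-mN/16}\le(2C)^N(T+1).$$
By Markov's inequality it remains to prove the theorem with
$\Lambda=C(1+\Lambda_1)$.

Let $I\subset[a,a+h]$ be dyadic with $|I|\le I_--a$. By continuity of $w$,
$$\int_IS_u(w_u)\,du=\int_IS_u(w_{I_-})\,du+\sum_{m\ge1}\sum_{I'}
\int_{I'}S_u(w_{I'_-}-w_{\hat I'_-})\,du ,$$
where $I'$ runs over the $2^m$ dyadic subintervals of $I$ of length
$2^{-m}|I|$. We have $\|w_{I'_-}-w_{\hat I'_-}\|\le2^{-m/2}\|w\|_{a,h}$.
The series $\sum2^m2^{-7m/8}2^{-m/2}$ converges, so
$$\Bigl\|\int_IS_u(w_u)\,du\Bigr\|_*\le C\Lambda_1|I|^{7/8}\|w\|_{a,h}.$$
The same telescoping gives, for arbitrary processes $y$ and $y'$,
$$\Bigl\|\int_Iy_uZ_{j,u}y'_u\,du\Bigr\|_*\le C\Lambda_1|I|^{7/8}
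\bigl(\|y\|_{a,h}\sup\|y'\|+\sup\|y\|\,\|y'\|_{a,h}\bigr).$$

Now take any $J\subset[a,a+h]$. The maximal dyadic intervals $I\subset J$ with
$|I|\le I_--a$ cover its interior, and there are at most six of each length.
Both bounds therefore hold for $J$. The last bracket also dominates
$\|yy'\|_{a,h}$. Applying the bounds to the terms of $G^\e(v)$ gives
\eqref{eq:A}. Applying them to the terms of $G^\e(v)-G^{\e'}(v)$ and of
$G^{\e'}(v)-G^{\e'}(v')$ gives \eqref{eq:B}.
\end{proof}

\section{A priori estimates}\label{sec:apriori}
In this section only \eqref{eq:A} and \eqref{eq:B} are used, with a given
value of $\Lambda$.

\subsection{Convolution with the heat kernel}
\begin{lem}\label{lem:heat}
Let $F$ be a process on $[a,a+h]$, $h\le1$, and let
$z_t=\int_a^tP_{t-u}F_u\,du$. Then
$$\|P_{\,\cdot\,-a}b\|_{a,h}\le C\|b\|,\qquad\|z\|_{a,h}\le Ch\sup\|F\| .$$
If $\|\int_JF_u\,du\|_*\le M|J|^{7/8}$ for all intervals $J\subset[a,a+h]$,
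then $\|z\|_{a,h}\le CMh^{3/4}$.
\end{lem}
\begin{proof}
By \eqref{eq:heat}, for $j=0,1$ and $\delta,r\le1$,
$$\|(P_\delta-1)\partial_r^jP_rb\|\le C(\delta/r)^{1/2}r^{-j}
\min\bigl(\|b\|,\,r^{-1/8}\|b\|_*\bigr).$$
The first two claims follow directly. For the third, put
$I_r=\int_{t-r}^tF_u\,du$ and integrate by parts:
$$z_t=P_{t-a}I_{t-a}-\int_0^{t-a}(\partial_rP_r)I_r\,dr .$$
This gives $\|z_t\|\le CM(t-a)^{3/4}$ and
$\|(P_\delta-1)z_t\|\le CM\delta^{1/2}(t-a)^{1/4}$. Finally,
$$z_{t+\delta}-z_t=(P_\delta-1)z_t+\int_t^{t+\delta}P_{t+\delta-u}F_u\,du ,$$
and by the first of these bounds the last integral has norm at most
$CM\delta^{3/4}$.
\end{proof}

\subsection{Coming down from infinity}
\begin{lem}\label{lem:step}
There is a constant $C_0$ with the following property. Let
$$R\ge R_0:=1+C_0\Lambda^2\sqrt\lambda,\qquad h=h(R):=(1+\lambda R^2)^{-1}.$$
Let $v$ be a solution of \eqref{eq:mild} which satisfies \eqref{eq:A}, with
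$\|v_a\|\le R$. Then on $[a,a+h]$
$$\sup\|v\|\le2R,\qquad\|v\|_{a,h}\le CR,\qquad
\|v_{a+h}\|\le\tfrac{31}{32}R .$$
\end{lem}
\begin{proof}
The number $\zeta=\lambda\Lambda h^{3/4}R$ satisfies
$\zeta\le\Lambda\lambda^{1/4}R^{-1/2}\le C_0^{-1/2}$, so we may assume that
it is as small as we like. Let $h'\le h$ be maximal such that $\|v_t\|\le2R$
on $[a,a+h']$, and put
$$z_t=-\lambda\int_a^tP_{t-u}G^\e_u(v_u)\,du .$$
For a fixed cutoff the integrand in \eqref{eq:mild} is bounded, so
$\|v\|_{a,h'}$ is finite. Lemma \ref{lem:heat} and \eqref{eq:A} give
$$\|z\|_{a,h'}\le C\zeta(1+\|v\|_{a,h'}),\qquad
\|v\|_{a,h'}\le CR+C\lambda hR^3+\|z\|_{a,h'} .$$
Since $\lambda hR^2\le1$ and $\zeta$ is small, it follows that
$\|v\|_{a,h'}\le CR$ and $\|z\|_{a,h'}\le C\zeta R$.

The process $y=v-z$ is selfadjoint, $y_a=v_a$, and as $\delta\downarrow0$
$$y_{t+\delta}=P_\delta(y_t-\delta\lambda v_t^3)+o(\delta).$$
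By the functional calculus,
$\|y_t-\delta\lambda y_t^3\|=\|y_t\|-\delta\lambda\|y_t\|^3$ for small
$\delta$. Also $\|P_\delta\|\le e^{-\delta}$ and
$\|v_t^3-y_t^3\|\le C\zeta R^3$. Hence the upper right derivative satisfies
$$D^+\|y_t\|\le-\|y_t\|-\lambda\|y_t\|^3+C\zeta\lambda R^3 .$$
When $\|y_t\|\ge R/2$, the right side is at most
$-(R+\lambda R^3)/16=-R/(16h)$. Therefore, on $[a,a+h']$,
$$\|v_t\|\le R\Bigl(1-\frac{t-a}{16h}\Bigr)+C\zeta R .$$
For $C\zeta\le1/32$ this forces $h'=h$ and proves the last bound.
\end{proof}

For a fixed cutoff, \eqref{eq:A} holds trivially on any bounded time interval
with a $\Lambda$ depending on $\e$ and $\sup\|X^\e\|$. The proof of the lemma
thus excludes explosion, and all solutions of \eqref{eq:mild} are global.
Theorem \ref{th:int} then supplies a $\Lambda$ independent of the cutoff.

\begin{theo}\label{th:down}
If a solution $v$ of \eqref{eq:mild} satisfies \eqref{eq:A} on
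$[t_0,t_0+T+1]$, then for $t_0<t\le t_0+T$
\begin{gather*}
\|v_t\|\le2\max(R_0,\|v_{t_0}\|),\\
\|v_t\|\le C\bigl(R_0+(\lambda(t-t_0))^{-1/2}\bigr).
\end{gather*}
\end{theo}
\begin{proof}
Repeated use of Lemma \ref{lem:step} with the same $R\ge R_0$ shows that once
$\|v\|\le R$, the norm never exceeds $2R$. This gives the first bound.

Now put $R_i=(32/31)^iR$ and start with an $i$ so large that
$\|v_{t_0}\|\le R_i$. Using the lemma with $R_i,R_{i-1},\dots,R_1$, we reach
the level $R$ after a time at most
$\sum_{i\ge1}h(R_i)\le C/(\lambda R^2)$. Choose $R\ge R_0$ so that this is at
most $t-t_0$.
\end{proof}

\subsection{Comparison of two solutions}
\begin{theo}\label{th:comp}
Let $v,v'$ be solutions with cutoffs $\e,\e'$, for which the inequalities of
Theorem \ref{th:int} hold on $[t_0,t_0+T+2]$.
\begin{enumerate}
\item If $\|v_{t_0}\|,\|v'_{t_0}\|\le R$, then for $t_0\le a\le t_0+T$
$$\|v\|_{a,1}\le C',\qquad
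\|v-v'\|_{a,1}\le C'\bigl(\|v_{t_0}-v'_{t_0}\|+\eta\bigr),$$
where $C'$ depends only on $R,T,\lambda,\Lambda$.
\item There are $\lambda_0>0$ and $C'$, depending only on $\Lambda$, such
that if $\lambda\le\lambda_0$ and $\e=\e'$, then for arbitrary initial
conditions and $t_0+\lambda^{-1}\le a\le t_0+T$
$$\|v\|_{a,1}\le C',\qquad
\|v_a-v'_a\|\le C'\,2^{-(a-t_0-1/\lambda)} .$$
\end{enumerate}
\end{theo}
\begin{proof}
Put $w=v-v'$ and write $w_t=P_{t-a}w_a+r_t$. If $\|v\|_{a,h}$ and
$\|v'\|_{a,h}$ are at most $M$, then Lemma \ref{lem:heat} and \eqref{eq:B}
give
\begin{equation}\label{eq:diff}
\|r\|_{a,h}\le C\lambda\Lambda(1+M)^2h^{3/4}\bigl(\|w\|_{a,h}+\eta\bigr).
\end{equation}

(1) Theorem \ref{th:down} and Lemma \ref{lem:step} provide such an $M$ for
all $a$ and all small $h$. Decreasing $h$ if necessary, we obtain
$\|w\|_{a,h}\le C(\|w_a\|+\eta)$, which we iterate. The norm
$\|\cdot\|_{a,1}$ is bounded by a multiple, depending on $h$, of the supremum
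of the norms $\|\cdot\|_{a',h}$ with $[a',a'+h]\subset[a,a+1]$.

(2) For $\lambda\le1$, Theorem \ref{th:down} bounds $v$ and $v'$ after the
time $t_0+\lambda^{-1}$ by a number $R$ depending only on $\Lambda$. By Lemma
\ref{lem:heat} and \eqref{eq:A},
$$\|v\|_{a,1}\le CR+C\lambda R^3+C\lambda\Lambda(1+R)(1+\|v\|_{a,1}).$$
For small $\lambda$ this gives a bound $M$, depending only on $\Lambda$, for
both solutions. Then \eqref{eq:diff} with $h=1$ and $\eta=0$ yields, again
for small $\lambda$, first $\|w\|_{a,1}\le C\|w_a\|$ and then
$$\|w_{a+1}\|\le\bigl(e^{-1}+C\lambda\Lambda(1+M)^2\bigr)\|w_a\|
\le\tfrac12\|w_a\| .\qedhere$$
\end{proof}

\section{The $q$-deformed field}\label{sec:field}
\subsection{The renormalized equation}
In this section we work in the Fock model. Call an adapted selfadjoint
process \emph{admissible} if $\|v\|_{a,1}<\infty$ for all $a$ in its time
interval. For such $v$, inequality \eqref{eq:B} with $v'=v$ and Lemma
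\ref{lem:heat} show that
$$\lim_{\e\to0}\int_{t_0}^tP_{t-u}G^\e_u(v_u)\,du$$
exists in $\X$. We say that $v$ solves the \emph{renormalized equation} if
\eqref{eq:mild} holds with this limit in place of the corresponding
integral.

The field $\phi=X+v$ is then a distribution whose values are bounded
operators. For a real continuous function $\chi$ of compact support,
$$\phi_t(\chi)=B(\psi_{t,\chi})+\int\chi(x)v_t(x)\,dx,\qquad
\psi_{t,\chi}(u,\cdot)=1_{u\le t}\,P_{t-u}\chi .$$
The first term is the norm limit of $\int\chi X^\e_t$.

\subsection{Existence and uniqueness}
\begin{theo}\label{th:field}
Let $-1<q<1$, $\lambda>0$, $\mu\in\R$, and let $\D$ be the plane or the torus.
\begin{enumerate}
\item For every initial condition $v_{t_0}$ the renormalized equation has a
unique admissible solution $v$ on $[t_0,\infty)$. The solutions $v^\e$ of
\eqref{eq:mild} converge to $v$ in $\X$, uniformly on bounded time
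intervals, at the rate $\e^{1/32}$.
\item For all $t>t_0$, independently of the initial condition,
$$\sup_{x\in\D}\|v_t(x)\|\le
C\bigl(1+\sqrt\lambda+(\lambda(t-t_0))^{-1/2}\bigr).$$
\item There is $\lambda_0=\lambda_0(q,\mu)>0$ such that for
$\lambda\le\lambda_0$ exactly one admissible solution is defined on the
whole time axis. It attracts every other solution exponentially fast in
$\X$. The joint distribution of its field $\phi$ is invariant under time
translations and isometries of $\D$, and is not $q$-Gaussian.
\end{enumerate}
\end{theo}
\begin{proof}
By Theorem \ref{th:int}, all of Section \ref{sec:apriori} applies with
$\Lambda=\Lambda_0$. By Theorem \ref{th:comp}(1) the family $v^\e$ is Cauchy
in each norm $\|\cdot\|_{a,1}$, at the stated rate. Its limit $v$ is
admissible. Inequality \eqref{eq:B} and Lemma \ref{lem:heat} allow us to
replace $G^\e(v^\e)$ by $G^\e(v)$ in the limit, so $v$ is a solution.

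Inequality \eqref{eq:diff} with $\eta=0$ also holds for two admissible
solutions of the renormalized equation, by passage to the limit in the
cutoff. If they agree at a time $a$, it shows that they agree on some
interval $[a,a+h]$. This proves (1). In particular every solution is a limit
of regularized ones, and inherits the bounds of Theorems \ref{th:down} and
\ref{th:comp}. This proves (2).

Let $\lambda$ be small. By Theorem \ref{th:comp}(2), the solutions started
from zero at the times $-m$ converge as $m\to\infty$. By Theorem
\ref{th:comp}(1) their limit is a solution on $\R$. The exponential estimate
shows that it is the only one and that it attracts all the others. Time
translations and isometries of $\D$ act on $H$ and induce trace preserving
automorphisms of $\A(H)$ commuting with $\Gamma$. They carry solutions on
$\R$ to solutions on $\R$, so the invariance follows from uniqueness.

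It remains to compute a fourth moment. For the stationary solution the norms
$\|v\|_{a,1}$ are bounded uniformly in $a$ and in small $\lambda$. Let
$t_0\to-\infty$ in the equation, and cut the integral into unit intervals;
the one ending at time $t-i$ carries a factor $e^{-i}$. Inequality
\eqref{eq:A} and Lemma \ref{lem:heat} give $\|v\|_{a,1}=O(\lambda)$. By
\eqref{eq:B} we may then replace $v^3+G(v)$ by $G(0)=Z_3-\mu Z_1$, at the
cost of an error $O(\lambda^2)$ in $v$.

Fix $\chi\ge0$, not identically zero, and put $\psi=\psi_{0,\chi}$. We obtain
$$\phi_0(\chi)=B(\psi+\lambda\mu f)-\lambda W(k)+O(\lambda^2)$$
in the operator norm, where $f\in H$ does not depend on $\lambda$ and
$$k=\lim_{\e\to0}\int_{-\infty}^0\int_\D(P_{-u}\chi)(y)\,
(\psi^\e_{u,y})^{\otimes3}\,dy\,du .$$
The kernel $k$ is an increasing limit of nonnegative functions, so
$\langle\psi^{\otimes3},k\rangle>0$. Wick products of different lengths are
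orthogonal. Hence
$$\tau(\phi_0(\chi)^4)-(2+q)\,\tau(\phi_0(\chi)^2)^2
=-4\lambda(1+q)(1+q+q^2)\langle\psi^{\otimes3},k\rangle+O(\lambda^2).$$
This is nonzero for small $\lambda$, whereas by \eqref{eq:wick} it vanishes
for a $q$-Gaussian field.
\end{proof}

\section{The planar limit}\label{sec:planar}
\subsection{The matrix $\Phi^4_2$ measure}
We return to the matrix model on $\T^2_n$. With $\e=0$, equation
\eqref{eq:mild} says that $\phi^{N,n}=X^0+v$ solves \eqref{eq:formal} with
$c=c_0$, which is of order $\log n$. This is a finite dimensional gradient
diffusion. Its invariant probability measure $\nu_{N,n}$, on Hermitian
matrix fields on $\T^2_n$, has a density proportional to
$$\exp\Bigl(-N^2\int_{\T^2_n}\Bigl[\tr\phi(1-\Delta)\phi
+\frac\lambda2\tr\phi^4-\lambda(2c_0+\mu)\tr\phi^2
-\lambda c_0(\tr\phi)^2\Bigr]dx\Bigr).$$
This is the Wick ordered quartic matrix model in 't~Hooft's scaling. For
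$\lambda=0$ it is the Gaussian free field, the law of $X^0_t$.

For real $\chi\in C(\T^2)$ put $\phi^{N,n}(\chi)=\int_{\T^2_n}\chi\phi^{N,n}$.
We say that the matrix fields \emph{converge strongly} to a field $\phi$ if,
for every noncommutative polynomial $Q$ and all test functions $\chi_i$,
\begin{align*}
\tr Q\bigl(\phi^{N,n}(\chi_1),\dots,\phi^{N,n}(\chi_l)\bigr)&\longrightarrow
\tau\bigl(Q(\phi(\chi_1),\dots,\phi(\chi_l))\bigr),\\
\bigl\|Q\bigl(\phi^{N,n}(\chi_1),\dots,\phi^{N,n}(\chi_l)\bigr)\bigr\|
&\longrightarrow\bigl\|Q(\phi(\chi_1),\dots,\phi(\chi_l))\bigr\|
\end{align*}
in probability as $N\to\infty$ and $n\to\infty$. No relation between $N$ and
$n$ is imposed. For time dependent fields each argument of $Q$ may be taken
at its own time.

\subsection{Convergence to the master field}
\begin{theo}\label{th:planar}
Let $\lambda>0$ and $\mu\in\R$.
\begin{enumerate}
\item A field $\phi^{N,n}$ of law $\nu_{N,n}$ can be coupled with a Gaussian
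free field $X^{N,n}$ so that, with probability at least $1-3e^{-N}$,
$$\max_x\|\phi^{N,n}(x)-X^{N,n}(x)\|\le
C(\lambda^{1/2}+\lambda^{-1/2}).$$
The constant does not depend on $N$ or $n$.
\item The matrix dynamics started from $v_{t_0}=0$ converge strongly to the
field of Theorem \ref{th:field} with $q=0$, $\D=\T^2$ and $v_{t_0}=0$.
\item There is $\lambda_0=\lambda_0(\mu)>0$ such that for
$\lambda\le\lambda_0$ the fields of law $\nu_{N,n}$ converge strongly to the
stationary field $\phi_0$ of Theorem \ref{th:field} with $q=0$ and
$\D=\T^2$.
\end{enumerate}
\end{theo}
\begin{proof}
(1) Start the dynamics at time $-1$ from a field of law $\nu_{N,n}$
independent of the noise. The solution is adapted, and at time $0$ it has law
$\nu_{N,n}$. Apply Theorem \ref{th:int} on $[-1,1]$ and then Theorem
\ref{th:down}.

(2) Fix $T$ and $\e>0$. By Theorems \ref{th:int} and \ref{th:comp}(1), with
probability at least $1-(T+3)e^{-N}$ the matrix solutions with cutoffs $0$
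and $\e$ differ on $[t_0,t_0+T]$ by at most $C'\e^{1/32}$. The constant $C'$
does not depend on $N$, $n$ or $\e$. Moreover
$$\nn{X^0_t(\chi)-X^\e_t(\chi)}\le C\sqrt\e\,\sup|\chi| .$$
The same approximations hold in the Fock model. It therefore suffices to
prove the convergence for a fixed $\e>0$. For $q=0$ we have
$\Gamma b=\tau(b)1$, so the equation has the same form in both models.

Uniformly in $n$,
$$\|\psi^\e_{t,x}-\psi^\e_{t',x'}\|\le C_\e(|t-t'|+|x-x'|)^{1/2}.$$
Fix $\delta>0$. By Kolmogorov's criterion there is $M$, independent of $N$
and $n$, such that with probability at least $1-\delta$ the field $X^\e$ on
$[t_0,t_0+T+1]\times\D$ is bounded by $M$ and is $\frac14$-H\"older with
constant $M$. We take $M$ so large that this also holds in the Fock model.

On this event \eqref{eq:A} holds with a $\Lambda$ depending only on $M$, $\e$
and $\mu$, so the solution is bounded by a fixed constant. Hence Picard
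iteration converges geometrically on steps of a fixed length. A fixed number
of iterations on each step approximates the solution within $\delta$. The
iterates are built from heat convolutions of bounded functions, so they are
bounded and equicontinuous, uniformly in $N$ and $n$. Replace all integrands
by their values on a sufficiently fine fixed grid, using nearest points on
$\T^2_n$. This adds another error of at most $\delta$ for large $n$.

We have now approximated each $\phi_t(\chi)$ by an expression formed from
finitely many values of $X^\e$ by sums, products and normalized traces. Its
shape is the same for all $N$ and $n$ and for the Fock model. Its
coefficients involve only $\lambda,\mu,c_\e$ and integrals of $\chi$ and of
the heat kernel over grid cells. As $n\to\infty$ the discrete heat kernel
converges to the continuous one. So these coefficients, and the covariances
of the finitely many values of $X^\e$, converge to their continuum values.

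These values of $X^\e$ are linear combinations of finitely many independent
GUE matrices. By the theorems of Voiculescu \cite{Voi} and of Haagerup and
Thorbj{\o}rnsen \cite{HaT}, the normalized trace and the operator norm of any
polynomial in independent GUE matrices converge almost surely to those of the
same polynomial in free semicircular operators. Free semicircular operators
are exactly the $B(e_i)$ for $q=0$ and orthonormal $e_i$. Letting
$\delta\to0$ proves (2).

(3) Let $\lambda_0$ be given by Theorem \ref{th:comp}(2) for the larger of
the two constants $\Lambda_0$, and let $T>1/\lambda$. Run two matrix
solutions from the time $-T$ with the same noise. Start one from an
independent field of law $\nu_{N,n}$ and the other from $v_{-T}=0$. At time
$0$ the first has law $\nu_{N,n}$. With probability at least $1-(T+3)e^{-N}$
the two then differ by at most $C'2^{-(T-1/\lambda)}$.

By (2), the second solution converges strongly to the free solution started
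from zero at time $-T$. At time $0$ this differs from the stationary free
solution by at most $C'2^{-(T-1/\lambda)}$ as well. Let $T\to\infty$.
\end{proof}

\section{Final remarks}
The boundedness of the deformed noise is what allows us to work on the whole
plane without weights. For matrices we have stayed on a fixed torus.

Several questions remain open. For large $\lambda$, Theorem
\ref{th:planar}(1) gives bounds uniform in $N$ and $n$, but we have not
proved that the measures converge, and more than one stationary field may
exist. In three space dimensions the averaging in time used in Lemma
\ref{lem:const} is insufficient, and a second renormalization is needed.
Finally, our constants diverge as $q\to1$. To recover the classical
$\Phi^4_2$ field from its bounded deformations, in the spirit of the
interpolation proposed in \cite{Sni}, one would need estimates in
$L^p(\tau)$ which are uniform in $q$.

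\end{document}
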